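\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{times}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[ruled]{algorithm}
\usepackage{algorithmic}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\E}{\mathbb{E}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\title{Exact Envy-Freeness with Negligible Incentives to Lie}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study cake cutting among $n$ strategic agents with private valuations. Envy-free allocations can now be found with polynomially many Robertson--Webb queries, but the protocols that find them offer no guarantee against manipulation. Can a polynomial protocol be exactly envy-free and leave almost nothing to gain from lying?

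We show that it can. Our protocol outputs a complete and exactly envy-free allocation after $\mathrm{poly}(n,\log(L/\epsilon))$ expected queries. No strategy, adaptive or coalitional, raises the expected utility of an agent whose value density is at most $L$ by more than $\epsilon$. A variant meets the query bound in the worst case and is $\epsilon$-strategyproof. The main ingredient is a structural theorem for arbitrary valuations: all but an exponentially small part of the cake can be cut into $n$ bundles such that \emph{every} assignment of the bundles to the agents can be completed, using that small part alone, to an exactly envy-free allocation. The bundles can therefore be handed out by lottery. For each fixed $n$, a dependence of order $\log(1/\epsilon)$ is necessary.
\end{abstract}

\section{Introduction}

Can people be trusted to describe their own preferences when those descriptions determine what they receive? The question is as old as the theory of fair division, and it is sharpest in \emph{cake cutting}, where a divisible, heterogeneous resource is shared by questioning the agents about it. The standard goal is \emph{envy-freeness}: every agent should value its own piece at least as much as any other. After decades of work, it is now known that polynomially many questions suffice to reach this goal, provided that the agents answer honestly~\cite{MS26,Aziz26}.

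If fairness only has to hold approximately, honesty is easy to secure. One cuts the cake into $n$ pieces that everybody reports to be nearly equal, and assigns them by lottery. Whatever an agent says, its expected utility is $1/n$~\cite{CLPP13,MT10,BM15}. Exact envy-freeness appears to rule the lottery out. If Bob is indifferent between two pieces and Alice reports the slightest preference for one of them, then she must receive it. An arbitrarily small reported difference thus controls who gets half of the cake.

For two agents there is a way around this. Let Bob cut the cake into halves $C_1,C_2$, and start with two empty bundles $B_1,B_2$. The \emph{gap} of a pair of pieces is the absolute difference between Alice's values for them. In each round Bob halves both $C_1$ and $C_2$, and matching a half of $C_1$ with a half of $C_2$ gives two new pairs. The pair with the larger gap becomes the new $(C_1,C_2)$. The other pair is added to the bundles, with Alice's preferred piece going to the bundle that she likes less. By the triangle inequality, the gap of $(B_1,B_2)$ never exceeds the gap of $(C_1,C_2)$. After $t$ rounds, we toss a coin for the bundles and let Alice choose between $C_1$ and $C_2$. Nobody is envious, however the coin falls. Yet the coin has decided everything except a crumb that is worth $2^{-t}$ to Bob.

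We would like to do the same for any number of agents. This is much harder, because there is no longer one cutter who can make all pieces exactly equal. Some pairs of agents may disagree substantially, while others disagree on scales that no bounded amount of refinement will reach. A single crumb has to repair the envy on all of these scales at once.

\subsection{Model and Results}

We work in the query model of Robertson and Webb~\cite{RW98}, described in Section~\ref{sec:model}. Our main technical result, in Section~\ref{sec:lottery}, holds for arbitrary nonatomic valuations.
\begin{itemize}
\item With $\mathrm{poly}(n,\log(1/\delta))$ queries, one can deterministically partition the cake into bundles $B_1,\ldots,B_n$ and a \emph{reserve} $R$ of length at most $\delta$, with the following property. For every assignment of the bundles to the agents, $R$ can be divided so that the resulting allocation is exactly envy-free. This division takes $\mathrm{poly}(n)$ queries in expectation (Theorem~\ref{thm:lottery}).
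\end{itemize}
In Section~\ref{sec:fair} we draw the strategic consequences.
\begin{itemize}
\item There is a complete, exactly envy-free protocol with $\mathrm{poly}(n,\log(L/\epsilon))$ expected queries in which honesty is an $\epsilon$-dominant strategy for every agent with density at most $L$. The guarantee covers adaptive strategies and coalitions, and honest play is an $\epsilon$-subgame perfect equilibrium. A variant with the same query bound in the worst case is $\epsilon$-strategyproof (Theorem~\ref{thm:main}).
\end{itemize}
In particular, the gain from lying can be made exponentially small in $n$ at polynomial cost, even if densities are exponentially large. As a complement, we check that the dependence on $\epsilon$ has the right form up to a polynomial: for each fixed $n\geq2$, even proportionality requires $\Omega(\log(1/\epsilon))$ queries (Theorem~\ref{thm:lower}).

As is usual in this model, we count queries only. We have not optimized the exponents, and we do not claim that the computation between queries is efficient.

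\subsection{Related Work}

Our starting point is the work of Br\^anzei, Caragiannis, Kurokawa and Procaccia~\cite{BCKP16}, who ask whether the fairness of discrete protocols survives strategic play. They prove that generalized cut and choose protocols have approximate subgame perfect equilibria, show that equilibria of the Selfridge--Conway protocol can create envy, and construct a protocol whose Nash equilibrium outcomes are the contiguous envy-free allocations. Their equilibria require each agent to know all valuations. We obtain an envy-free approximate equilibrium that consists of answering honestly and requires no such knowledge. Our protocol uses randomness and numerical values, so it lies outside their class.

Deterministic strategyproof cake cutting is subject to strong impossibility results, both in the query model~\cite{KLP13,BM15} and under direct revelation~\cite{BST23}. Constant bounds on the factor gained by manipulation are known for some envy-free direct revelation mechanisms~\cite{BTWY23}. Chen et al.~\cite{CLPP13} and Mossel and Tamuz~\cite{MT10} observed that a random assignment of a \emph{perfect} partition is envy-free and truthful in expectation. Perfect partitions cannot be found with finitely many queries~\cite{RW98}. Br\^anzei and Miltersen~\cite{BM15} therefore use nearly perfect partitions, which keeps truthfulness in expectation but gives only approximate fairness. The idea of a lottery over bundles comes from these papers. Our contribution is to make it compatible with exact envy-freeness.

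For honest agents, the finite protocol of Brams and Taylor~\cite{BT95} was followed by a bounded one~\cite{AM16}, a single-exponential one~\cite{YB26}, randomized polynomial ones~\cite{MS26,FH26}, and the deterministic polynomial protocol of Aziz~\cite{Aziz26}. We use the last of these as a subroutine. The closest result to Theorem~\ref{thm:lottery} is Aziz's repair lemma, which builds on work of Psomas~\cite{Psomas26} and of Alon and Graur~\cite{AG21}. It removes small envy using the unallocated cake, but it may \emph{reassign the bundles} according to the reports. That is the step a manipulator can exploit, and Theorem~\ref{thm:lottery} avoids it.

Several of our tools are classical. Turning a disagreement into strict advantage goes back to~\cite{BT95,RW97}, and randomly sampled points are used for exact envy-freeness in~\cite{MS26}. The two-agent example is a form of differencing~\cite{KK82}, and the reserve acts like an absorber in extremal combinatorics~\cite{RRS06}. The proofs use barycentric spanners~\cite{AK08}, the sunflower lemma~\cite{ER60}, the assignment game~\cite{SS71}, the Steinitz lemma~\cite{GS80}, and an exchangeability argument in the style of~\cite{GW01}.

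\section{The Model}
\label{sec:model}

The cake is $[0,1]$, and there are $n\geq 2$ agents. Agent $i$ has a \emph{valuation} $V_i$, which is a nonatomic Borel probability measure. We write $\lambda$ for length, and say that $V_i$ has \emph{density at most $L$} if $V_i\leq L\lambda$. A \emph{piece} is a finite union of intervals, and endpoints are ignored.

An \emph{allocation} $X=(X_1,\ldots,X_n)$ consists of disjoint pieces. It is \emph{complete} if it covers the cake, \emph{proportional} if $V_i(X_i)\geq1/n$ for all $i$, and \emph{envy-free} if $V_i(X_i)\geq V_i(X_j)$ for all $i,j$. A complete envy-free allocation is proportional. The agent-by-agent union of envy-free allocations of disjoint pieces is envy-free.

\subsection{Protocols}

A protocol may use randomness and two kinds of queries.
\begin{itemize}
\item $\mathit{Evaluate}_i(x,y)$ returns $V_i([x,y])$.
\item $\mathit{Cut}_i(x,\alpha)$ returns a point $y$ with $V_i([x,y])=\alpha$.
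\end{itemize}
A \emph{mark} is $0$, $1$, or a point that has appeared in a query or an answer. The endpoints of allocated pieces must be marks.

Our protocols record every agent's value for every interval between consecutive marks, so a new mark costs at most $n+1$ queries. An \emph{ordered piece} is a piece whose intervals are listed in some order, not necessarily from left to right. It can be treated as a cake of its own. To cut off a prefix of a given value, one locates the relevant interval from the records and makes one new mark.

We use the following result as a black box.

\medskip\noindent\textbf{Aziz's theorem}~\cite[Theorem 1]{Aziz26}. \emph{For $n\geq2$ agents with finite nonnegative nonatomic measures, a deterministic protocol finds a complete envy-free allocation with $O(n^7\log n)$ queries, for every choice of valid answers to cut queries.}

\subsection{The Game}

A \emph{strategy} specifies an agent's answers as a function of everything that has happened so far, including all earlier answers and coin tosses. We assume that an agent's answers are always consistent with some valuation. The protocol can enforce this by replacing inconsistent answers. An agent is \emph{honest} if it answers according to $V_i$. Its utility is its true value for the cake it receives, and it maximizes expected utility.

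Honesty is \emph{$\epsilon$-dominant} if, whatever strategies the others use, no strategy yields more than $\epsilon$ above it. A strategy profile is an \emph{$\epsilon$-subgame perfect Nash equilibrium} ($\epsilon$-SPNE) if no agent can gain more than $\epsilon$ by deviating after any history. A protocol is \emph{$\epsilon$-strategyproof} if, when all other agents answer according to fixed valuations, an agent cannot gain more than $\epsilon$ by answering according to a fixed false valuation.

\section{Bundles That Can Be Assigned by Lottery}
\label{sec:lottery}

\begin{theorem}
\label{thm:lottery}
Let $0<\delta<1/2$. A deterministic protocol with $O(n^{15}\log^5(n/\delta))$ queries partitions the cake into pieces $B_1,\ldots,B_n,R$ with the following properties.
\begin{enumerate}[(1)]
\item $\lambda(R)\leq\delta$, and $V_i(R)\leq\delta$ for all $i$.
\item For every permutation $\pi$, a randomized protocol with $O(n^{10})$ expected queries partitions $R$ into $Z_1,\ldots,Z_n$ such that the allocation $(B_{\pi(i)}\cup Z_i)_{i=1}^n$ is envy-free.
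\end{enumerate}
\end{theorem}

It is not enough for the bundles to be nearly equal. Two agents may value the reserve identically and disagree very slightly about the bundles. Then no division of the reserve can rescue the assignment in which each holds the bundle that the other prefers. So every disagreement about the bundles must be outweighed by a disagreement inside the reserve. Moreover, one indivisible spot of disagreement can be given to only one agent, while many pairs may need it. The following definition addresses both issues.

Fix
\begin{equation}
\label{eq:parameters}
T=10n^5,\qquad N=64n^3T,\qquad \gamma=\frac{1}{2n^2N}.
\end{equation}
A \emph{combination} is a signed measure $u=\sum_i u_iV_i$ with real coefficients. For a finite family $\cC$ of disjoint pieces, let $\theta_{\cC}(u)$ be the $T$-th largest of the numbers $|u(C)|$, $C\in\cC$. We set $\theta_{\cC}(u)=0$ if $\cC$ has fewer than $T$ members.

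\begin{definition}
\label{def:absorbing}
A partition $B_1,\ldots,B_n,R$, together with a family $\cW$ of disjoint pieces of $R$ called \emph{witnesses}, is \emph{absorbing} if $V_i(R)>0$ for all $i$, and
\[
|u(B_j)-u(B_l)|\leq\gamma\,\theta_{\cW}(u)\qquad\text{for all } j,l \text{ and all combinations } u.
\]
\end{definition}

This condition is unchanged when the bundles are permuted. Because it quantifies over all combinations, it also covers differences between valuations that are arbitrarily small.

\subsection{Preparing the Bundles}

\begin{proposition}
\label{prop:prepare}
An absorbing partition with $\lambda(R)\leq\delta$ and $V_i(R)\leq\delta$ for all $i$ can be found deterministically with $O(n^{15}\log^5(n/\delta))$ queries.
\end{proposition}

The proof is in Appendix~\ref{app:prepare}. In each round we cut the unused cake into many parts and set aside a few whose value vectors dominate all the others. We shrink these to tiny witnesses, which may cost an exponential factor in their ability to dominate. To compensate, we use the pigeonhole principle and the sunflower lemma to find $n$ disjoint groups of the other parts whose values agree to an even higher exponential precision. One group is added to each bundle. Finding the groups requires no new cut, so it cannot uncover a new disagreement.

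\subsection{Absorbing the Envy}

\begin{proposition}
\label{prop:attempt}
Suppose that an absorbing partition is given, with its values recorded. There is a randomized procedure with $O(n^{10})$ queries that either reports failure or finds an envy-free allocation $X$ with $B_i\subseteq X_i\subseteq B_i\cup R$ for all $i$. On every profile of valuations it fails with probability at most $1/2$.
\end{proposition}

The proof is in Appendix~\ref{app:attempt}. We cut the reserve into cells and separate the few cells that carry large disagreements from the rest. The former are sold in an artificial market, whose equilibrium gives each agent a margin over each other agent in proportion to their disagreement. The latter are reordered so that they can serve as money. Paying the exact amounts due requires new cuts, which might reveal disagreements larger than the margins. We place these cuts at random, and show that they are unlikely to reveal more than the earlier random cuts did.

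\begin{proof}[Proof of Theorem~\ref{thm:lottery}]
Apply Proposition~\ref{prop:prepare}. Given $\pi$, relabel the bundles so that agent $i$ holds $B_i$, and repeat the procedure of Proposition~\ref{prop:attempt} until it succeeds. The expected number of attempts is at most two. Finally, divide the unused part of $R$ by Aziz's theorem, treating it as an ordered piece. This costs $O(n^8\log n)$ queries and preserves envy-freeness.
\end{proof}

\section{Fair Equilibria}
\label{sec:fair}

We now assign the bundles at random. Protocol $\cP$ is given as Algorithm~\ref{alg:main}. If dishonest agents keep it running forever, everyone is left with the bundle received in step 2.

\begin{algorithm}[ht]
\caption{Protocol $\cP$, with parameters $\epsilon$ and $L$.}
\label{alg:main}
\begin{algorithmic}[1]
\STATE Compute $B_1,\ldots,B_n,R$ by Proposition~\ref{prop:prepare}, with $\delta=\epsilon/L$.
\STATE Draw a uniformly random permutation $\pi$, and give $B_{\pi(i)}$ to agent $i$.
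\STATE Repeat the procedure of Proposition~\ref{prop:attempt} for this assignment until it succeeds.
\STATE Divide the rest of $R$ by Aziz's protocol.
\end{algorithmic}
\end{algorithm}

\begin{theorem}
\label{thm:main}
Let $0<\epsilon<1/2$ and $L\geq1$.
\begin{enumerate}[(1)]
\item On every profile of valuations, honest play of $\cP$ produces a complete envy-free allocation after $O(n^{15}\log^5(nL/\epsilon))$ expected queries. Whenever $\cP$ halts, no honest agent is envious, whatever the others do.
\item For an agent with density at most $L$, the expected utilities under any two strategy profiles differ by at most $\epsilon$. Hence honesty is $\epsilon$-dominant for this agent, and joining a coalition cannot gain it more than $\epsilon$. If all densities are at most $L$, honest play is an $\epsilon$-SPNE.
\item There is a variant of $\cP$ that halts within $O(n^{15}\log^5(nL/\epsilon))$ queries on every execution, always outputs a complete allocation in which no honest agent is envious, and is $\epsilon$-strategyproof for agents with density at most $L$.
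\end{enumerate}
\end{theorem}

\begin{proof}
The first sentence of (1) follows from Theorem~\ref{thm:lottery}. For the second, a finite execution is also an honest execution for some profile in which the honest agents have their true valuations. The output is envy-free for that profile.

For the same reason, step 1 ends within its query bound, with $\lambda(R)\leq\epsilon/L$, under any strategies. Let agent $i$ have density at most $L$, and condition on the outcome of step 1. Then $r=V_i(R)\leq\epsilon$. Since $\pi$ is drawn afterwards, the expected true value of $i$'s bundle is $(1-r)/n$. The remaining steps add between $0$ and $r$. So the expected utility lies in the interval
\[
\left[\frac{1-\epsilon}{n},\ \frac{1-\epsilon}{n}+\epsilon\right].
\]
This holds after any history that precedes the lottery. After any later history, only $V_i(R)\leq\epsilon$ is still at stake. This proves (2).

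For (3), run $\cP$ with $\epsilon/2$ in place of $\epsilon$, and allow only $\lceil\log_2(2/\epsilon)\rceil$ attempts in step 3. If all of them fail, cancel the assignment and apply Aziz's protocol to the whole cake. The output is always complete and envy-free for the reports, so an honest agent gets at least $1/n$. If all agents answer according to fixed valuations, true or false, cancellation has probability at most $\epsilon/2$. A misreporting agent therefore expects at most $1/n+\epsilon/2+\epsilon/2$.
\end{proof}

Lying is nearly neutral in expectation, as it is under the lottery over a perfect partition. What honesty adds is certainty: the honest agent gets at least $1/n$, and envies nobody, in every realization that halts.

The protocol makes some marks of its own, in order to control the length of $R$. Some versions of the model, such as the one in~\cite{BCKP16}, allow evaluations only at points returned by cut queries. In that case one replaces $\lambda$ by $V_1$ in Appendix~\ref{app:prepare} and uses the corresponding implementation of Aziz's protocol, which is also given in~\cite{Aziz26}. All marks are then made by agents, and $R$ is still worth at most $\delta$ to every honest agent. The bound on the gain from lying then applies to any agent whose valuation is at most $L$ times that of some other, honest agent.

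One may ask whether $\epsilon$ can be removed from the query bound. It cannot, even for nearly uniform valuations and a weaker notion of fairness.

\begin{theorem}
\label{thm:lower}
Let $n\geq2$, $q\geq1$ and $\epsilon<2^{-14}n^{-4}4^{-q}$. Suppose that, on continuous densities with values in $[1/2,3/2]$, a protocol is $\epsilon$-strategyproof and halts with probability one with a proportional, possibly incomplete, allocation. Then on some such profile it asks more than $q$ queries with probability greater than $1/(32n^2)$.
\end{theorem}

The proof is in Appendix~\ref{app:lower}. With few queries, a narrow bump in the densities behaves like an indivisible good, and the rest of the cake behaves like money. The incentive constraints then create a deficit, much as in bilateral trade~\cite{MS83}.

Two questions remain. The first is whether the dependence on $L$ can be removed while keeping the dependence on $\epsilon$ polylogarithmic. The second is whether one protocol can have both the worst-case query bound of Theorem~\ref{thm:main}(3) and the protection against adaptive strategies of Theorem~\ref{thm:main}(2).

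\appendix

\section{Proof of Proposition~\ref{prop:prepare}}
\label{app:prepare}

We begin with a construction that is also used in Appendix~\ref{app:attempt}. Write $V(C)=(V_1(C),\ldots,V_n(C))$. For a family $\cS$ of pieces, put $\|u\|_{\cS}=\max_{S\in\cS}|u(S)|$, which is $0$ for the empty family.

A \emph{basis} of a finite family $\cC$ is a subfamily $\cS$ of at most $n$ pieces such that every $V(C)$, $C\in\cC$, is a linear combination of the vectors $V(S)$, $S\in\cS$, with coefficients in $[-1,1]$. A basis exists. Among the linear bases of the span of the vectors $V(C)$ that are formed from these vectors, take one of maximum volume, and apply Cramer's rule. If all the vectors vanish, take the empty family. For every combination $u$, a basis satisfies
\begin{equation}
\label{eq:basis}
|u(C)|\leq n\|u\|_{\cS}\qquad(C\in\cC).
\end{equation}

To \emph{peel} $\cC$, remove a basis $\cS_1$, then a basis $\cS_2$ of what remains, and so on up to $\cS_T$. Ties are broken by a fixed rule that depends only on the family. The removed pieces, at most $nT$ in number, are \emph{heavy}, and the others are \emph{light}.

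\begin{lemma}
\label{lem:peel}
Let $\cH$ be the family of heavy pieces of $\cC$, and let $u$ be a combination.
\begin{enumerate}[(a)]
\item Every light piece $C$ satisfies $|u(C)|\leq n\theta_{\cH}(u)$.
\item $\theta_{\cC}(u)\leq n\theta_{\cH}(u)$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $C$ is light and $u(C)\neq0$, then by \eqref{eq:basis} each of the $T$ disjoint bases contains a piece $S$ with $|u(S)|\geq|u(C)|/n$. This gives (a). For (b), assume $\theta_{\cC}(u)>0$ and consider $T$ pieces with $|u(C)|\geq\theta_{\cC}(u)$. Either all of them are heavy, or (a) applies to one of them.
\end{proof}

Call $\lambda,V_1,\ldots,V_n$ the \emph{size measures}. A piece can be split into $Q$ parts of equal size under any one of them with at most $Q-1$ marks. If its size is zero, any split will do, and empty parts are allowed.

\begin{lemma}
\label{lem:shrink}
Given a family $\cS$ of at most $n$ disjoint pieces and an integer $d\geq1$, with $n(n+1)d$ marks one can find a family $\cS'$ of at most $n$ disjoint subpieces such that each has measure at most $2^{-d}$ under every size measure, and
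\[
\|u\|_{\cS}\leq(2n)^{(n+1)d}\,\|u\|_{\cS'}\qquad\text{for every combination } u.
\]
\end{lemma}
\begin{proof}
Perform the following step $d$ times for each size measure: halve every piece of the current family under that measure, and keep a basis of the halves. For any $u$, halving reduces $\|u\|$ by a factor of at most $2$. By \eqref{eq:basis}, passing to a basis reduces it by a factor of at most $n$.
\end{proof}

The next lemma rests on the sunflower lemma of Erd\H{o}s and Rado~\cite{ER60}: among more than $k!\,(n-1)^k$ distinct sets of size $k$, there are $n$ whose pairwise intersections are all equal.

\begin{lemma}
\label{lem:sunflower}
Let $k\geq1$ be an integer and $0<\beta\leq1$, with $4^k>(3k/\beta)^n$. Any list of at least $4nk^2$ vectors in $[-1,1]^n$ contains $n$ disjoint nonempty sublists whose sums differ pairwise by at most $\beta$ in every coordinate.
\end{lemma}
\begin{proof}
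The number of sublists of size $k$ is at least $\binom{4nk^2}{k}\geq(4nk)^k\geq4^kn^kk!$. Their sums lie in $[-k,k]^n$, which is covered by at most $(3k/\beta)^n<4^k$ cubes of side $\beta$. Some cube therefore contains the sums of more than $n^kk!$ sublists. Choose $n$ of these with equal pairwise intersections, and delete their common part. The remainders are disjoint, and the differences between their sums are unchanged. They are nonempty because the chosen sublists are distinct and have the same size.
\end{proof}

\paragraph{Parameters.} For an integer $k$, define
\begin{align*}
Q&=nT+4nk^2, & J&=(n+1)\,Q\,\lceil\ln(2/\delta)\rceil,\\
d&=\lceil\log_2(2nTJ/\delta)\rceil, & \beta&=\frac{\gamma}{Jn^2(2n)^{(n+1)d}}.
\end{align*}
Then $d=O(\log(nk/\delta))$ and $\log(3k/\beta)=O(n\log n\cdot\log(nk/\delta))$. So the hypothesis $4^k>(3k/\beta)^n$ holds for $k=\lceil c\,n^2\log n\cdot\log(n/\delta)\rceil$, where $c$ is a sufficiently large absolute constant. We fix this $k$.

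\paragraph{The protocol.} Initially the bundles and $\cW$ are empty, and the \emph{pool} is the whole cake. We perform $J$ rounds, cycling through the $n+1$ size measures. A round with size measure $\mu$ has three steps.
\begin{enumerate}
\item Split the pool into $Q$ parts of equal $\mu$-measure, and peel this family. Let $\cS_1,\ldots,\cS_T$ be the bases.
\item Represent each light part by its coefficients in the basis $\cS_T$, padded with zeros to a vector in $[-1,1]^n$. There are at least $4nk^2$ light parts, so Lemma~\ref{lem:sunflower} gives $n$ disjoint nonempty groups of them. Let $P_1,\ldots,P_n$ be the unions of these groups. Move $P_j$ from the pool to $B_j$, for each $j$.
\item Apply Lemma~\ref{lem:shrink} to each $\cS_g$, and move the pieces of the resulting family $\cS'_g$ from the pool to $\cW$.
\end{enumerate}
At the end, $R$ is the union of the pool and the witnesses.

\paragraph{The reserve is small.} A round with measure $\mu$ removes at least a $1/Q$ fraction of the pool's $\mu$-measure. Each size measure is used in $Q\lceil\ln(2/\delta)\rceil$ rounds, so the final pool has measure at most $\delta/2$ under each of them. The witnesses have total measure at most $nTJ2^{-d}\leq\delta/2$.

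\paragraph{The partition is absorbing.} In the first round, some part has positive value for agent $i$. By \eqref{eq:basis} and Lemma~\ref{lem:shrink} with $u=V_i$, so does some member of $\cS'_1$. Hence $V_i(R)>0$.

Now fix a round and a combination $u$. By the choice of the groups,
\[
|u(P_j)-u(P_l)|\leq n\beta\|u\|_{\cS_T}.
\]
For every $g\leq T$, the members of $\cS_T$ were present when $\cS_g$ was chosen, so $\|u\|_{\cS_T}\leq n\|u\|_{\cS_g}$. Using Lemma~\ref{lem:shrink}, we get
\[
|u(P_j)-u(P_l)|\leq n^2\beta(2n)^{(n+1)d}\min_{g\leq T}\|u\|_{\cS'_g}\leq\frac{\gamma}{J}\,\theta_{\cW}(u).
\]
The last inequality holds because $\cS'_1,\ldots,\cS'_T$ are $T$ disjoint subfamilies of the final family $\cW$. Summing over the $J$ rounds gives the inequality of Definition~\ref{def:absorbing}.

\paragraph{Queries.} Put $\ell=\log(n/\delta)$. Then $Q=O(n^6\ell^2)$, $J=O(n^7\ell^3)$ and $d=O(\ell)$. A round makes at most $Q+Tn(n+1)d=O(n^7\ell^2)$ marks. Each mark costs at most $n+1$ queries, for a total of $O(n^{15}\ell^5)$. \qed

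\section{Proof of Proposition~\ref{prop:attempt}}
\label{app:attempt}

We describe the procedure in four steps, and then show that it succeeds with probability at least $1/2$. The constants $T,N,\gamma$ are those of \eqref{eq:parameters}.

\paragraph{Step 1: Cells.} Order $R$ so that every witness is consecutive, and regard $R$ as an interval. Mark the ends of the witnesses. Each agent marks $N-1$ points that divide $R$ into $N$ parts of equal value to it. After that, each agent $i$ marks $N$ independent random points with distribution $V_i/V_i(R)$ on $R$. Such a point is obtained by asking for a prefix of uniformly random value.

Let $\cC$ be the family of \emph{cells} into which these marks divide $R$. Marks made earlier for other purposes are ignored here. Peel $\cC$, let $\cH$ be the family of heavy cells, and let $M$ be the union of the light cells. Each cell is worth at most $V_i(R)/N$ to agent $i$, and $nT/N\leq1/2$. Hence $V_i(M)\geq V_i(R)/2>0$. Define
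\[
U_i=\frac{V_i}{V_i(M)},\qquad D_{ij}=U_i-U_j,\qquad \theta_{ij}=\theta_{\cH}(D_{ij}).
\]
Note that $U_i$ and $D_{ij}$ are combinations, that $U_i(M)=1$ and $U_i(R)\leq2$, and that $U_i(C)\leq2/N$ for every cell $C$. Envy-freeness is the same for the $U_i$ as for the $V_i$.

Each witness is divided into at most $2nN$ cells. Together with Lemma~\ref{lem:peel}(b), this gives, for every combination $u$,
\[
\gamma\,\theta_{\cW}(u)\leq 2nN\gamma\,\theta_{\cC}(u)\leq2n^2N\gamma\,\theta_{\cH}(u)=\theta_{\cH}(u).
\]
Let $e_j=U_j(B_j)-U_j(B_1)$. Applying Definition~\ref{def:absorbing} to $U_j$ and to $D_{ij}$, we obtain
\begin{equation}
\label{eq:offset}
|e_j|\leq2\gamma\leq\frac1N,\qquad U_i(B_j)-U_i(B_1)\leq e_j+\theta_{ij}.
\end{equation}

\paragraph{Step 2: Selling the heavy cells.} This step uses no queries.

\begin{lemma}
\label{lem:market}
There are disjoint unions $G_1,\ldots,G_n$ of heavy cells, and numbers $p_1,\ldots,p_n$, such that $0\leq p_j\leq U_j(G_j)$ for all $j$ and
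\[
U_i(G_i)-p_i\ \geq\ U_i(G_j)-p_j+5n^2\theta_{ij}\qquad\text{for all } i\neq j.
\]
\end{lemma}
\begin{proof}
Let $K=10n^2$. For each unordered pair $s=\{a,b\}$ of distinct agents, open a \emph{store} in which a heavy cell $C$ has the list price $\rho_s(C)=(U_a(C)+U_b(C))/2$. Every agent $j$ sends $K$ buyers to every store $s$. Each of these buyers wants at most one cell and values $C$ at $U_j(C)-\rho_s(C)$. Each cell can be sold only once, across all stores. The number of buyers is $n\binom n2K<T$.

By linear programming duality for maximum-weight bipartite matching~\cite{SS71}, there are a matching of buyers to cells and surcharges $q(C)\geq0$ with the following two properties. Unsold cells have surcharge zero. Every buyer of agent $j$ in store $s$ obtains the surplus
\[
a_{j,s}=\max\Bigl\{0,\ \max_{C\in\cH}\bigl(U_j(C)-\rho_s(C)-q(C)\bigr)\Bigr\},
\]
where an unmatched buyer has surplus zero. Let $G_j$ be the union of the cells obtained by $j$'s buyers, and let $p_j\geq0$ be the sum of their list prices and surcharges. Then
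\[
U_j(G_j)-p_j=K\sum_s a_{j,s}\geq0.
\]

Fix $i\neq j$ and put $\sigma=\{i,j\}$. The quantity $U_i(G_j)-p_j$ is a sum of contributions of $j$'s buyers. A buyer who obtains $C$ in store $s$ contributes $U_i(C)-\rho_s(C)-q(C)$, and an unmatched buyer contributes zero. In a store $s\neq\sigma$, the contribution is at most $a_{i,s}$. In store $\sigma$ we have $U_i-\rho_\sigma=-(U_j-\rho_\sigma)$, so a matched buyer contributes $-a_{j,\sigma}-2q(C)\leq-a_{j,\sigma}$. An unmatched buyer in that store contributes $0=-a_{j,\sigma}$. Therefore
\[
\bigl(U_i(G_i)-p_i\bigr)-\bigl(U_i(G_j)-p_j\bigr)\geq K(a_{i,\sigma}+a_{j,\sigma}).
\]
If $\theta_{ij}=0$, we are done. Otherwise there are $T$ heavy cells with $|D_{ij}(C)|\geq\theta_{ij}$. One of them is unsold and so has no surcharge. It offers a surplus of at least $\theta_{ij}/2$ to $i$ or to $j$ in store $\sigma$. The right-hand side is thus at least $K\theta_{ij}/2=5n^2\theta_{ij}$.
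\end{proof}

\paragraph{Step 3: Turning the light cells into money.} We use the Steinitz lemma in the form proved by Grinberg and Sevast'yanov~\cite{GS80}: in a real normed space of dimension $m$, finitely many vectors of norm at most one that sum to zero can be ordered so that every partial sum has norm at most $m$.

Associate with each light cell $C$ the vector $(D_{21}(C),\ldots,D_{n1}(C))$. These vectors sum to zero, because $U_i(M)=1$ for all $i$. Apply the Steinitz lemma in their span, taking as unit ball the convex hull of the vectors and their negatives. Reorder the cells of $M$ accordingly, keeping the order within each cell. Since $D_{ij}=D_{i1}-D_{j1}$ is a linear function of the vector, every prefix $P$ of $M$ that consists of whole cells satisfies
\begin{equation}
\label{eq:steinitz}
|D_{ij}(P)|\leq(n-1)\max_{C\text{ light}}|D_{ij}(C)|\leq(n-1)\min\{n\theta_{ij},\,2/N\}.
\end{equation}
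The second inequality uses Lemma~\ref{lem:peel}(a). Write $M_t$ for the prefix of $M$ that ends at the point $t$. Allowing for one partial cell, we get
\begin{equation}
\label{eq:coarse}
|D_{ij}(M_t)|\leq2n/N\qquad\text{for every } t\in M.
\end{equation}

\paragraph{Step 4: Paying the agents.} Put
\[
m_j=\frac1{4n}-p_j-e_j.
\]
Since $0\leq p_j\leq U_j(G_j)\leq2nT/N=1/(32n^2)$ and $|e_j|\leq1/N$, we have $1/(8n)\leq m_j\leq3/(8n)$. Draw $r$ uniformly from $[1/(8n),3/(8n)]$. Ask each agent $j$ for points $y_j,z_j$ of $M$ with
\[
U_j(M_{y_j})=\frac{j-1}{n}+r,\qquad U_j(M_{z_j})=\frac{j-1}{n}+r+m_j.
\]
Let $A_j=M_{z_j}\setminus M_{y_j}$, so that $U_j(A_j)=m_j$. By \eqref{eq:coarse} and $2n/N<1/(8n)$, both $U_1(M_{y_j})$ and $U_1(M_{z_j})$ lie strictly between $(j-1)/n$ and $j/n$. The pieces $A_j$ are therefore disjoint.

Set $X_j=B_j\cup G_j\cup A_j$. All values of these pieces are recorded. Output $X$ if it is envy-free, and report failure otherwise. The procedure has made $O(nN)=O(n^9)$ new marks, and so has used $O(n^{10})$ queries.

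\paragraph{The probability of success.} Call a point $t\in R$ \emph{good} if it lies in the interior of a cell, and the part $C'$ of that cell preceding $t$ satisfies
\[
|u(C')|\leq n^2\theta_{\cH}(u)\qquad\text{for every combination } u.
\]
Let $b_j$ be the measure, under $V_j/V_j(R)$, of the points that are not good. It is a random variable determined by Step 1.

\begin{lemma}
\label{lem:sample}
$\E[b_j]\leq2nT/N$ for every agent $j$.
\end{lemma}
\begin{proof}
Condition on all marks of Step 1 other than the $N$ random marks of agent $j$. Draw one more independent point $t$ from $V_j/V_j(R)$. Then $\E[b_j]$ is the probability that $t$ is not good. Since $V_j$ is nonatomic, these $N+1$ points are almost surely distinct from one another and from the other marks.

Let $\cC^+$ be the family of cells obtained by adding the mark $t$, and let $\cH^+$ be the family of its heavy cells. The family $\cH^+$ depends only on the set of marks, and its cells have at most $2nT$ endpoints in total. The $N+1$ random points are exchangeable. So $t$ is an endpoint of a cell of $\cH^+$ with probability at most $2nT/(N+1)$.

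Suppose that it is not. Then $C'$ is light in $\cC^+$, and $\cH^+\subseteq\cC$. Applying Lemma~\ref{lem:peel}(a) to $\cC^+$ and Lemma~\ref{lem:peel}(b) to $\cC$ gives, for every $u$,
\[
|u(C')|\leq n\theta_{\cH^+}(u)\leq n\theta_{\cC}(u)\leq n^2\theta_{\cH}(u).
\]
Thus $t$ is good.
\end{proof}

Condition on Step 1, which determines the order of $M$ and the numbers $m_j$. Each of $U_j(M_{y_j})$ and $U_j(M_{z_j})$ is uniform on an interval of length $1/(4n)$. Each of $y_j$ and $z_j$ therefore has density at most $4n$ with respect to $U_j$, and at most $8n$ with respect to $V_j/V_j(R)$. The way an agent breaks ties is immaterial, because a prefix value has more than one valid answer for only countably many values. By Lemma~\ref{lem:sample}, the probability that one of the $2n$ points is not good is at most
\[
2n\cdot8n\cdot\frac{2nT}{N}=\frac12.
\]

Suppose that all $2n$ points are good. By \eqref{eq:steinitz}, a good point $t\in M$ satisfies $|D_{ij}(M_t)|\leq2n^2\theta_{ij}$. Consequently
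\[
U_i(A_j)\leq m_j+4n^2\theta_{ij}.
\]
For $i\neq j$, we combine this with \eqref{eq:offset} and Lemma~\ref{lem:market}:
\begin{align*}
U_i(X_j)-U_i(B_1)&\leq e_j+\theta_{ij}+U_i(G_j)+m_j+4n^2\theta_{ij}\\
&=\frac1{4n}+U_i(G_j)-p_j+(4n^2+1)\theta_{ij}\\
&\leq\frac1{4n}+U_i(G_i)-p_i\\
&=e_i+U_i(G_i)+m_i\\
&=U_i(X_i)-U_i(B_1).
\end{align*}
So $X$ is envy-free. \qed

\section{Proof of Theorem~\ref{thm:lower}}
\label{app:lower}

Put $\eta=1/(16n^2)$, $m=128n^24^q$ and $v=1/(4m)$. Suppose, for a contradiction, that on every profile the protocol asks more than $q$ queries with probability at most $\eta/2$.

Divide the cake into $m$ equal intervals, and choose one of them, $I$, uniformly at random. Let $\tau$ be the probability measure whose density is the symmetric tent of height $2m$ on $I$. Put $D=\tau-\lambda$ and $V^a=\lambda+aD$. For $0\leq a\leq v$, the density of $V^a$ is continuous and takes values in $[1/2,3/2]$. In the profile $\langle a,b\rangle$, agent 1 has $V^a$, agent 2 has $V^b$, and all others have $\lambda$. Probabilities and expectations below are over both $I$ and the coins of the protocol.

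\begin{lemma}
\label{lem:hidden}
For fixed $a,b\in[0,v]$, the probability that the protocol makes a mark in the interior of $I$ on $\langle a,b\rangle$ is at most $\eta$.
\end{lemma}
\begin{proof}
Simulate each query by two \emph{prefix queries}, which ask either for the value of $[0,r]$ or for the endpoint of the prefix of value $r$. Call a prefix query \emph{near} if $I$ meets $[r-1/m,r+1/m]$. For a given $r$, this happens for at most four choices of $I$. Every valuation in the profile gives $[0,t]$ a value within $v<1/m$ of $t$. So a query that is not near marks a point outside $I$, and its answer depends only on whether $I$ is to the left or to the right of $r$.

Fix the coins. Until a near query occurs, the first $2q$ prefix queries follow a binary tree with fewer than $4^q$ query nodes. The probability that one of them is near is thus at most $4\cdot4^q/m=\eta/2$. The protocol goes beyond them with probability at most $\eta/2$.
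\end{proof}

Let $0<a\leq v$ and $0\leq b\leq a/(2n)$, and let $X$ be proportional for $\langle a,b\rangle$. Summing the utilities, and using $D\leq1$, gives
\begin{equation}
\label{eq:surplus}
aD(X_1)+bD(X_2)\geq0,\qquad\lambda(X_i)\geq\frac1n-v\geq\frac3{4n}\quad\text{for all } i.
\end{equation}
If the interior of $I$ contains no mark, then agent 1 receives all of $I$. Otherwise it would receive none of $I$, and we would have $aD(X_1)+bD(X_2)\leq-3a/(4n)+a/(2n)<0$.

We now examine two deviations from the profile $\langle v,0\rangle$.

\emph{Agent 1 reports $V^{\eta v}$.} On $\langle\eta v,0\rangle$, we always have $D(X_1)\geq0$ by \eqref{eq:surplus}, and $\lambda(X_1)\leq1/n$ because the other agents get proportional shares. Lemma~\ref{lem:hidden} then gives $\E[D(X_1)]\geq(1-\eta)(1-1/n)$. Since $V^v=V^{\eta v}+(1-\eta)vD$, the deviation yields an expected true value of at least
\[
\frac1n+(1-\eta)^2\Bigl(1-\frac1n\Bigr)v\ \geq\ \frac1n+\Bigl(1-\frac1n\Bigr)v-2\eta v.
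\]

\emph{Agent 2 reports $V^b$, where $b=v/(2n)$.} On $\langle v,b\rangle$, with probability at least $1-\eta$ agent 2 receives none of $I$, and then $D(X_2)\leq-3/(4n)$. Hence $\E[D(X_2)]\leq-3/(4n)+2\eta\leq-1/(2n)$. Since $\lambda=V^b-bD$, the deviation yields an expected true value of at least
\[
\frac1n+\frac{v}{4n^2}.
\]

By $\epsilon$-strategyproofness, applied for each $I$ and then averaged, honest play on $\langle v,0\rangle$ gives agents 1 and 2 at least these amounts minus $\epsilon$. Every other agent gets at least $1/n$. On the other hand, the sum of the utilities on $\langle v,0\rangle$ is always at most
\[
1+vD(X_1)\leq1+v\bigl(1-\lambda(X_1)\bigr)\leq1+\Bigl(1-\frac1n\Bigr)v+v^2.
\]
Comparing the two bounds, and using $v\leq1/(16n^2)$, we find
\[
2\epsilon\geq\frac{v}{4n^2}-2\eta v-v^2\geq\frac{v}{16n^2}.
\]
This says that $\epsilon\geq2^{-14}n^{-4}4^{-q}$, a contradiction. \qed

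\end{document}
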